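# Szegő–Widom asymptotics for Bergman polynomials on archipelagos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the strong asymptotics of the polynomials orthogonal with respect to area on a finite union of Jordan domains. Holes and continuous weights are allowed. This is the planar counterpart of Widom's 1969 theorem. No smoothness is assumed. Under a log-log condition on the conformal welding, satisfied by all quasicircles and all piecewise analytic curves, the asymptotic formula holds if and only if the welding is asymptotically symmetric in measure. Thus it holds for Lipschitz domains and analytic cusps, and fails for the von Koch snowflake. Exponential cusps show that the log-log condition is sharp.

## 1. Introduction

Write $dA=dx\,dy/\pi$. An *archipelago* is a union $G=G_1\cup\dots\cup G_N$ of bounded Jordan domains with disjoint closures. Put $\Gamma_j=\partial G_j$, $\Gamma=\partial G$ and $\Omega=\hat{\mathbb C}\setminus\overline G$. Let $g$ and $\omega$ be the Green function and the harmonic measure of $\Omega$ for the point $\infty$. Let $\Phi=e^{g+i\tilde g}=z/\operatorname{cap}\Gamma+O(1)$. This function is multivalued if $N\ge2$.

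Throughout, $\mu$ is a finite positive measure on $G$ that equals $w\,dA$ outside a compact set $Z\subset G$, where $w$ is continuous and positive on $\overline G$. In particular, the islands may have holes. Let $p_n=\kappa_nz^n+\cdots$, $\kappa_n>0$, be the orthonormal polynomials of $\mu$, and put
$$W_n=\frac{n+1}{\kappa_n^2\,(\operatorname{cap}\Gamma)^{2n+2}}.$$

### Previous results

*One island.* For area measure and analytic $\Gamma$, Carleman [C] proved that $W_n\to1$ and $p_n\sim\sqrt{n+1}\,\Phi^n\Phi'$. Suetin [Su] treated smooth curves, and Stylianopoulos [St] piecewise analytic curves without cusps; see also [MW]. For quasicircles, $W_n\to1$ if and only if the columns of the Grunsky matrix tend to zero in norm [St, BS]. That criterion has been verified for $C^{1,\alpha}$ and piecewise analytic quasicircles. Hübner [H] treats Hölder weights on $C^{1,\alpha}$ domains. Henegan and Miña-Díaz [HM] give full expansions for a disc with circular holes, under a convergence assumption. Holes do not affect $\kappa_n$ to leading order [SSST].

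*Several islands.* For measures on a system of smooth curves, strong asymptotics are due to Widom [W]. For area measure, Gustafsson, Putinar, Saff and Stylianopoulos [GPSS] proved $W_n\asymp1$ for analytic boundaries, and found exact asymptotics for the lemniscates $|z^N-1|<r^N$. Ransford [R] recently proved $W_n\le1$ for area measure on any compact set. To my knowledge, the asymptotics of $W_n$ and $p_n$ were unknown even for two disjoint discs.

### The limit objects

As in [W], we use multivalued holomorphic functions on $\Omega$ with single-valued modulus, with a branch fixed at $\infty$. Continuation along loops multiplies such a function by a character of $\pi_1(\Omega)$. The characters form a torus of dimension $N-1$. The character $\chi$ of $\Phi$ takes the value $e^{2\pi i\omega(\Gamma_j)}$ on a loop around $\Gamma_j$.

Let $H^2(\alpha)$ be the Hardy space of functions with character $\alpha$, and put
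$$\|f\|^2=\int_\Gamma|f|^2\,\frac{d\omega}{w},\qquad k(\alpha)=\max\{|f(\infty)|^2:\ f\in H^2(\alpha),\ \|f\|\le1\}.$$
Let $f_\alpha$ be the extremal function with $f_\alpha(\infty)>0$, and define
$$d\sigma_\alpha=|f_\alpha|^2\,\frac{d\omega}{w},\qquad S_\alpha(z)=\frac1{f_\alpha(z)}\int\frac{d\sigma_\alpha(t)}{z-t}.$$
If $N=1$ and $w=1$, then $k=1$ and $S=\Phi'/\Phi$.

### The conditions on the boundary

Parametrize $\Gamma_j$ clockwise by harmonic measure. This gives $\gamma_j:\mathbb R\to\Gamma_j$ with period $L_j=2\pi\omega(\Gamma_j)$ and $d\omega=dx/2\pi$. Fix a Riemann map $\varphi_j:\mathbb D\to G_j$. The *welding* $\tau_j$ is an increasing homeomorphism of $\mathbb R$ with
$$\gamma_j(x)=\varphi_j(e^{-i\tau_j(x)}).$$
We usually drop the index $j$. Put
$$D(x,\delta)=\frac{\tau(x+2\delta)-\tau(x-2\delta)}{\tau(x+\delta)-\tau(x-\delta)},\qquad r(x,\delta)=\frac{\tau(x+\delta)-\tau(x)}{\tau(x)-\tau(x-\delta)},$$
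and $D^*(x)=\sup_{\delta>0}D(x,\delta)\ge2$. Consider two conditions on a curve $\Gamma_j$:

- **(L)** $\displaystyle\int_0^{L}\log\log D^*(x)\,dx<\infty$.
- **(F)** $r(\cdot,\delta)\to1$ in measure on $[0,L]$ as $\delta\to0$.

### New results

**Theorem 1.** *Suppose every $\Gamma_j$ satisfies (L). Then $W_n\asymp1$, and the following are equivalent.*

1. *Every $\Gamma_j$ satisfies (F).*
2. $W_n-k(\chi^{n+1})\to0$.
3. $p_n=\sqrt{n+1}\;\Phi^{n+1}\,\big(S_{\chi^{n+1}}+o(1)\big)$ *uniformly on compact subsets of $\Omega$.*

*If they hold, then $|p_n|^2d\mu-d\sigma_{\chi^{n+1}}\to0$ weakly, and each compact subset of $\Omega$ contains at most $N-1$ zeros of $p_n$ for large $n$.*

For $w=1$ we have $k\le1$, with equality only at the trivial character. So under (2), if $N\ge2$, then $\limsup W_n=1$ but $W_n$ has no limit. If the numbers $\omega(\Gamma_j)$ are rationally independent, its limit points fill the interval $[\min k,1]$.

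**Theorem 2.** *The curve $\Gamma_j$ satisfies (L) and (F) in each of the following cases.*

- **(a)** $\int_0^L\log^+\log^+(1/\tau')\,dx<\infty$. *Here $\tau'$ is the density of interior harmonic measure with respect to $\omega$.*
- **(b)** *There is a function $0<\varrho\le1$ with $\log\varrho\in L^1(\omega)$ such that, for $\omega$-a.e. $z\in\Gamma_j$, an open disc of radius $\varrho(z)$ centred at $\varphi_j(0)$ can be slid inside $G_j$ until it touches $z$. This includes all piecewise analytic curves, with or without cusps.*
- **(c)** *$\Gamma_j$ is a rectifiable quasicircle, for example a Lipschitz curve.*

*Moreover, every quasicircle satisfies (L). It satisfies (F) if and only if*
$$\frac{\gamma(x+\delta)-\gamma(x)}{\gamma(x)-\gamma(x-\delta)}\to1\quad\text{in measure as }\delta\to0.\tag{1.1}$$
*In particular, (2) and (3) fail if some $\Gamma_j$ is a von Koch snowflake.*

**Theorem 3.** *Let $\mu=dA$ on $G=\{x+iy:\ 0<x<1,\ |y|<\exp(-x^{-a})\}$, where $a>0$. Then $W_n\to1$ if $a<1/2$, and $W_n\to0$ if $a\ge1/2$.*

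These curves are rectifiable, so they satisfy (F). Hence (L) cannot be dropped from Theorem 1. The case $a=1/2$ also shows that $L^1$ cannot be replaced by weak $L^1$ in Theorem 2(a) or (b).

The upper bound needs no hypotheses. For a general domain $\Omega$, define $k$ by taking $\|f\|^2$ to be the value at $\infty$ of the least harmonic majorant of $|f|^2$. The following sharpens Ransford's inequality.

**Theorem 4.** *Let $\mu=dA$ on any compact set of positive area, and let $\Omega$ be the unbounded component of its complement. Then $W_n\le k(\chi^{n+1})$ for every $n\ge0$.*

We obtain no error rates, and no pointwise asymptotics inside $G$. Section 8 shows that the convergence assumption of [HM], conjectured there to hold always, can fail.

Standard facts about harmonic measure and conformal and quasiconformal maps are used freely; see [GM, P]. From now on **$m=n+1$**, and $M$ is the centred Hardy–Littlewood maximal operator.

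## 2. Preliminaries

Choose $\epsilon>0$ so that $g$ has no critical point in $\{0<g\le3\epsilon\}$. This set consists of $N$ collars. After a shift of the parameter, $\gamma_j$ extends continuously to a periodic map of the strip $0\le\operatorname{Im}\zeta\le3\epsilon$ onto the $j$th closed collar. The extension is locally conformal inside and satisfies $\Phi(\gamma_j(\zeta))=e^{-i\zeta}$. We continue multivalued functions to each collar along a fixed path and regard them as functions of $\zeta=x+iy$.

The extremal property of $f_\alpha$ gives $\langle f,f_\alpha\rangle=f(\infty)/\sqrt{k(\alpha)}$. Hence
$$\|f-f_\alpha\|^2=\|f\|^2+1-2\operatorname{Re}f(\infty)/\sqrt{k(\alpha)},\qquad f\in H^2(\alpha).\tag{2.1}$$

Fix points $z_j\in G_j$. Every character $\beta$ is the character of a function $E_\beta=\prod_j(z-z_j)^{s_j}$ with $s_j$ real, $\sum s_j=0$ and $E_\beta(\infty)=1$. Both $|E_\beta|$ and its reciprocal are bounded. We choose the $s_j$ to tend to $0$ as $\beta\to1$.

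**Lemma 5.** *The function $k$ is positive and continuous. Each $S_\alpha$ is holomorphic and has at most $N-1$ zeros in $\Omega\setminus\{\infty\}$. If $\alpha'\to\alpha$, then $f_{\alpha'}\to f_\alpha$ and $S_{\alpha'}\to S_\alpha$ locally uniformly on the universal cover, and $f_{\alpha'}\to f_\alpha$ in $L^2_{\rm loc}(\mathbb R)$ on each boundary line.*

*Proof.* Multiplication by $E_\beta$ maps $H^2(\alpha)$ onto $H^2(\alpha\beta)$, and $|E_\beta|\to1$ uniformly as $\beta\to1$. This gives the claims on $k$. By (2.1), $\|f_{\alpha\beta}/E_\beta-f_\alpha\|\to0$, which gives the claims on $f_{\alpha'}$.

Let $C_\alpha(z)=\int(z-t)^{-1}d\sigma_\alpha(t)$. Suppose $f_\alpha$ has a zero of order $l$ at $z_0$. The functions $f_\alpha(t)(t-z_0)^{-i}$, $1\le i\le l$, vanish at $\infty$, so they are orthogonal to $f_\alpha$. Thus $C_\alpha$ vanishes to order at least $l$ at $z_0$, and $S_\alpha$ is holomorphic. The convergence $S_{\alpha'}\to S_\alpha$ is clear away from the zeros of $f_\alpha$, and follows near them from the maximum principle.

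The same orthogonality shows that $C_\alpha=0$ in $G$. So the logarithmic potential of $\sigma_\alpha$ is constant on each $G_j$. It is constant on $\overline{G_j}$, because a domain is non-thin at its boundary points. By the continuity principle it is continuous in $\mathbb C$. Therefore $C_\alpha\,dz$ extends by reflection to the Schottky double of $\Omega$, which has genus $N-1$. The extension has two simple poles, hence $2N-2$ symmetrically placed zeros. At most $N-1$ of them lie in $\Omega$. ∎

**Lemma 6.** *Let $\Omega_1\ni\infty$ be a domain with analytic boundary, Green function $g_1$ and harmonic measure $\omega_1$. Near $\overline{\Omega_1}$, let $\phi\ge0$ be harmonic and let $u$ be holomorphic with $u=O(z^{-m})$ at $\infty$. Then*
$$m\int\phi|u|^2\,d\omega_1\le\int_{\Omega_1}\phi|u'|^2\,dA.$$

*Proof.* The function $e^{2mg_1}|u|^2$ is locally the squared modulus of a holomorphic function, also at $\infty$. So $v=|u|^2(1-e^{2mg_1})$ is smooth and $\Delta v\le4|u'|^2$. On the boundary $v=0$, and its outer normal derivative satisfies $\partial_\nu v\,ds=4\pi m|u|^2d\omega_1$. Apply Green's formula to $\phi$ and $v$. ∎

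**Lemma 7.** *Let $U_m\in W^{1,2}_{\rm loc}(\mathbb C)$ be holomorphic near $\infty$ and vanish at $\infty$. Then $\int|\partial U_m|^2dA=\int|\bar\partial U_m|^2dA$. If these integrals are bounded and $U_m\to0$ in $L^2_{\rm loc}$, then*
$$\int\phi\,\big(|\partial U_m|^2-|\bar\partial U_m|^2\big)\,dA\to0\qquad\text{for all }\phi\in C(\hat{\mathbb C}).$$

*Proof.* If $\phi$ is smooth and constant near $\infty$, integration by parts shows that the integral equals $\int\overline{U_m}\,(\partial\phi\,\bar\partial U_m-\bar\partial\phi\,\partial U_m)\,dA$. Such $\phi$ are dense in $C(\hat{\mathbb C})$. ∎

The next lemma applies even if $\Gamma$ has positive area.

**Lemma 8.** *Let $V$ be continuous on $\mathbb C$ and $C^1$ off $\Gamma$, with $\nabla V\in L^2(\mathbb C\setminus\Gamma)$. If each $V\circ\gamma_j$ is Lipschitz on $\mathbb R$, then $V\in W^{1,2}_{\rm loc}(\mathbb C)$ and $\nabla V=0$ a.e. on $\Gamma$.*

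*Proof.* We may assume $V$ is real. All but countably many horizontal lines $l$ have $\omega(l)=0$. For such a line, the Lipschitz hypothesis shows that $V(l\cap\Gamma)$ has length zero. So for $[a,b]\subset l$,
$$|V(b)-V(a)|\le|V([a,b])|\le\int_{[a,b]\setminus\Gamma}|\nabla V|.$$
The same holds for vertical lines. Thus $V$ is absolutely continuous on almost every such line, with derivative bounded by $1_{\mathbb C\setminus\Gamma}|\nabla V|$. ∎

## 3. The upper bound, and the equivalence of (2) and (3)

Let
$$Q_m(z)=\int\frac{\overline{p_n(t)}}{z-t}\,d\mu(t),\qquad F_m=\sqrt m\,\Phi^mQ_m\quad\text{in }\Omega .$$
By orthogonality, $Q_m=\kappa_n^{-1}z^{-m}+O(z^{-m-1})$. So $F_m$ is holomorphic with character $\chi^m$, and
$$F_m(\infty)=\sqrt{W_n}.\tag{3.1}$$

**Proof of Theorem 4.** Here $\int|\bar\partial Q_m|^2dA=1$, so $\int_\Omega|Q_m'|^2dA\le1$ by Lemma 7. Exhaust $\Omega$ by domains $\Omega_i$ with analytic boundaries. For $l\le i$, subharmonicity and Lemma 6 give
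$$m\int e^{2mg_i}|Q_m|^2\,d\omega_l\le m\int|Q_m|^2\,d\omega_i\le1.$$
Letting $i\to\infty$ and then $l\to\infty$ gives $\|F_m\|\le1$. Now use (3.1). ∎

We return to an arbitrary archipelago; neither (L) nor (F) is used in this section. Fix a smooth function $0\le\eta\le1$ that vanishes near $Z$ and equals $1$ outside a compact subset of $G$.

Put $U_m=\eta Q_m$, a continuous function in $W^{1,2}_{\rm loc}$. Since $p_n\to0$ weakly in $L^2(\mu)$, compactness of the Cauchy transform gives $Q_m\to0$ in $L^2$ on bounded subsets of $\operatorname{supp}\eta$. Hence $U_m\to0$ in $L^2_{\rm loc}$, and $\bar\partial U_m=1_G\,\eta w\,\overline{p_n}+o(1)$ in $L^2$.

Let $\psi\ge0$ be continuous on $\overline G$. Let $\phi\in C(\hat{\mathbb C})$ equal $\psi/w$ on $\overline G$ and be harmonic in $\Omega$. Apply Lemma 6 on $\{g>t\}$, let $t\to0$, and then apply Lemma 7. This gives
$$\int_\Gamma\psi|F_m|^2\frac{d\omega}{w}+\int_G\frac\psi w|\partial U_m|^2dA\le\int\phi|\partial U_m|^2dA\le\int\psi|p_n|^2d\mu+o(1).\tag{3.2}$$
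With $\psi=1$ we get $\|F_m\|\le1+o(1)$. By (3.1),
$$W_n\le k(\chi^m)+o(1).\tag{3.3}$$

Now assume (2). Then (2.1), (3.1) and (3.2) force
$$\|F_m-f_{\chi^m}\|\to0,\qquad\int_G|\partial U_m|^2dA\to0.\tag{3.4}$$
Consider a subsequence along which $\chi^m\to\alpha$. By (3.2), every weak limit of $|p_n|^2d\mu$ dominates $\sigma_\alpha$. Both are probability measures, so they are equal. Since $(p_n(z)-p_n(t))/(z-t)$ is orthogonal to $p_n$,
$$\frac{p_n(z)}{\sqrt m\,\Phi(z)^m}=\frac1{F_m(z)}\int\frac{|p_n(t)|^2}{z-t}\,d\mu(t).$$
The right side tends to $S_\alpha$ locally uniformly away from the zeros of $f_\alpha$, and hence everywhere by the maximum principle.

Together with Lemma 5 and Hurwitz's theorem, this proves (3) and the last assertions of Theorem 1. Conversely, (3) implies (2), because the coefficients of $1/z$ in $p_n/(\sqrt m\,\Phi^m)$ and in $S_\alpha$ are $W_n^{-1/2}$ and $k(\alpha)^{-1/2}$.

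## 4. The lower bound

Assume (L). We prove that $\liminf W_n>0$, and that $W_n\ge k(\chi^m)-o(1)$ if (F) also holds. With (3.3), this gives $W_n\asymp1$ and (1)⇒(2).

The idea is to test $p_n$ against $\bar\partial V_m$, where $V_m$ is close to $\Phi^{-m}f_{\chi^m}$ in $\Omega$. That function itself may have no extension to $G$ of finite energy, so we first damp its derivative where the welding is bad.

It suffices to argue along a subsequence of any given subsequence. So assume $\chi^m\to\alpha$. If (F) holds, we may also assume that on each curve, for a.e. $x$,
$$\frac{\tau(x+t/m)-\tau(x)}{\tau(x+1/m)-\tau(x)}\to t\quad\text{locally uniformly in }t\in\mathbb R.\tag{4.1}$$
Indeed, for rational $t$ with denominator $q$, this quotient is a continuous function of finitely many translates of $r(\cdot,1/(qm))$. So it tends to $t$ in measure. A diagonal argument and monotonicity give (4.1).

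### Step 1. A damping factor

On each curve put
$$\ell=\log(3\log D^*)>0,\qquad b=\exp\big(-98(M\sqrt\ell)^2\big),\qquad\lambda(x,\delta)=\max\{1,\log D(x,\delta)\}.$$
By (L) and the $L^2$ maximal theorem, $\log b\in L^1(\omega)$.

If $|x'-x|\le\delta/2$, then $D(x,\delta)\le D^*(x')^3$, so $\ell(x')\ge\log\lambda(x,\delta)$. Averaging $\sqrt\ell$ over $(s-7\delta/2,s+7\delta/2)$ gives
$$b(s)\le\lambda(x,\delta)^{-2}\qquad\text{for }|s-x|\le3\delta.\tag{4.2}$$

Fix $h\in H^2(\alpha)$ with $h(\infty)\ne0$ and $|h|\le Cb$ on $\Gamma$. Such an $h$ is bounded. We claim that $|h(\infty)|^2/\|h\|^2$ can be made arbitrarily close to $k(\alpha)$.

To see this, let $O_R$ be the outer function with modulus $\min(1,Rb/|f_\alpha|)$ and $O_R(\infty)>0$. As $R\to\infty$, $\log|O_R|\to0$ in $L^1(\omega)$. So $O_R\to1$ locally uniformly, and its character $\beta_R$ tends to $1$. Take $h=f_\alpha O_R/E_{\beta_R}$ with $R$ large.

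Constants below may depend on $h$. Decrease $\epsilon$ so that $h\ne0$ on $\{g=\epsilon\}$. Put
$$h_m=hE_{\chi^m/\alpha},\qquad v_m=\Phi^{-m}h_m.$$
Then $v_m$ is single-valued, and $h_m\to h$ uniformly on bounded parts of each strip.

### Step 2. The boundary function

Work in one strip. Let $O$ be the $L$-periodic outer function in the upper half-plane with $|O|=\text{const}\cdot b$ on $\mathbb R$ and mean value $1$ on horizontal lines. Let $a_m$ be the mean value of $v_m$ on horizontal lines, so that $|a_m|\le Ce^{-3m\epsilon}$. Define $u_m$ by
$$u_m'=im(v_m-a_mO),\qquad u_m(3i\epsilon)=0.$$
Then $u_m$ is periodic and Lipschitz on the closed strip, and $|u_m'|\le Cmb$ a.e. on $\mathbb R$. Integrating down from the top of the strip gives
$$u_m(\zeta)=e^{im\zeta}\int_0^{m(3\epsilon-y)}e^{-t}h_m(\zeta+it/m)\,dt+\mathcal O(me^{-3m\epsilon}).\tag{4.3}$$
So the $u_m$ are uniformly bounded, and
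$$|u_m-v_m|\le Ce^{-my}/m\qquad\text{for }\epsilon\le y\le2\epsilon.\tag{4.4}$$
At every $x$ where $h$ has a nontangential limit, (4.3) and the Lipschitz bound give
$$e^{-imx}u_m(x+t/m)\to h(x)e^{it}\quad\text{locally uniformly in }t\in\mathbb R.\tag{4.5}$$

The key estimate is that, for $\delta\le\epsilon$ and $\lambda=\lambda(x,\delta)$,
$$\operatorname*{osc}_{[x-2\delta,\,x+2\delta]}u_m\le C\min(1,m\delta)\,\lambda^{-1/2}.\tag{4.6}$$
If $m\delta\le\lambda$, then by (4.2) the oscillation is at most $Cm\delta\lambda^{-2}$, which suffices.

Suppose $m\delta>\lambda$ and $|s-x|\le2\delta$. Seen from $s+iy$ with $0<y\le\delta$, the base of the square $(s-\delta,s+\delta)\times(0,2\delta)$ has harmonic measure at least $1/4$. By (4.2) and the two-constants theorem, $|h_m(s+iy)|\le C\lambda^{-1/2}$. Then (4.3) gives $|u_m(s)|\le C\lambda^{-1/2}+Ce^{-m\delta}\le C\lambda^{-1/2}$. This proves (4.6).

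### Step 3. The interior energy

By the *energy* of $V$ we mean $\int(|\partial V|^2+|\bar\partial V|^2)\,dA$. By Douglas's formula, the harmonic extension of $u_m$ from $\Gamma_j$ to $G_j$ has energy
$$\mathcal E_m=2\iint_{0\le s<L,\ s<t<s+L/2}|u_m(s)-u_m(t)|^2\,d\Lambda,\qquad d\Lambda=\frac{d\tau(s)\,d\tau(t)}{4\pi^2|e^{i\tau(s)}-e^{i\tau(t)}|^2}.$$

Let $\Pi(x,\delta)=[x-2\delta,x-\delta]\times[x+\delta,x+2\delta]$, where $\delta\le\delta_0=\min(\epsilon,L/8)$. Let $t_1<t_2<t_3<t_4$ be the images of the four endpoints under $\tau$. Since $t_4-t_1$ stays away from $2\pi$,
$$\Lambda(\Pi(x,\delta))\le C\log\frac{(t_3-t_1)(t_4-t_2)}{(t_3-t_2)(t_4-t_1)}\le C\log D(x,\delta).$$
Together with (4.6), this yields
$$e_m(x,\rho):=\iint_{\Pi(x,\rho/m)}|u_m(s)-u_m(t)|^2\,d\Lambda\le C\min(1,\rho^2),\qquad\rho\le m\delta_0.\tag{4.7}$$

By translation and scale invariance,
$$\int_0^\infty\!\!\int_{\mathbb R}1_{\Pi(x,\delta)}(s,t)\,\frac{dx\,d\delta}{\delta^2}=c_0\qquad\text{for all }s<t,\tag{4.8}$$
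where $0<c_0<\infty$. Pairs with $2\delta_0\le t-s\le L/2$ contribute $\mathcal O(1)$ to $\mathcal E_m$. Hence
$$\frac{\mathcal E_m}m=\frac2{c_0}\int_0^{m\delta_0}\!\!\int_0^Le_m(x,\rho)\,\frac{dx\,d\rho}{\rho^2}+\mathcal O(1/m).$$
By (4.7), $\mathcal E_m=\mathcal O(m)$.

If (F) holds, then (4.1) and (4.5) show that, for a.e. $x$ and every $\rho$,
$$e_m(x,\rho)\to|h(x)|^2\iint_{\Pi(0,\rho)}\frac{|e^{is}-e^{it}|^2}{4\pi^2(s-t)^2}\,ds\,dt.$$
Dominated convergence, justified by (4.7), and (4.8) now give
$$\frac{\mathcal E_m}m\to2\int_0^\infty\frac{|1-e^{it}|^2}{4\pi^2t^2}\,dt\int_0^L|h|^2dx=\int_{\Gamma_j}|h|^2d\omega.\tag{4.9}$$

### Step 4. The test function

Let $\theta$ be a smooth cutoff equal to $1$ on $[0,\epsilon]$ and to $0$ on $[2\epsilon,\infty)$. In $\Omega$ put $V_m=v_m+\theta(g)(u_m-v_m)$. In $G$ let $V_m$ be $\eta$ times the harmonic extension of $u_m$. The harmonic extensions are uniformly bounded, so the factor $\eta$ changes the energy by $\mathcal O(1)$.

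By Lemma 8, $V_m\in W^{1,2}_{\rm loc}$ and $\Gamma$ carries no energy. By (4.4),
$$|\bar\partial V_m|\le Cm^{-1}e^{-mg}\,1_{\{\epsilon\le g\le2\epsilon\}}\quad\text{in }\Omega.\tag{4.10}$$
The energy in $\{g\ge\epsilon\}$ is exponentially small. For $y<\epsilon$ we have $V_m'=im(e^{im\zeta}h_m-a_mO)$. Substituting $y=t/m$, we find
$$m^{-1}1_\Omega|\partial V_m|^2dA\to|h|^2d\omega\quad\text{weakly}.\tag{4.11}$$
So the total energy is $\mathcal O(m)$, and the numbers
$$I_m=\Big(\frac1m\int_G|\bar\partial V_m|^2\,\frac{dA}w\Big)^{1/2}$$
are bounded.

If (F) holds, the total energy is $2m\int|h|^2d\omega+o(m)$, by (4.9) and (4.11). By Lemma 7, exactly half of it comes from $\partial V_m$. By (4.11), that half is already carried by $\Omega$, up to $o(m)$. Hence (4.11) also holds without the factor $1_\Omega$. Applying Lemma 7 to $V_m/\sqrt m$ gives $m^{-1}|\bar\partial V_m|^2dA\to|h|^2d\omega$ weakly. Thus
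$$I_m\to\|h\|\qquad\text{under (F)}.\tag{4.12}$$

### Step 5. Duality

The function $p_nV_m$ vanishes at $\infty$, so
$$\frac{p_n(z)V_m(z)}{\sqrt m}=\frac1{\sqrt m}\int\frac{p_n(t)\,\bar\partial V_m(t)}{z-t}\,dA(t),\qquad z\in\Omega.\tag{4.13}$$
Since $V_m$ vanishes near $Z$, the Cauchy–Schwarz inequality gives $m^{-1/2}\int_G|p_n\bar\partial V_m|\,dA\le I_m$.

Let $J_m=\max_{g\ge\epsilon}|p_n|e^{-mg}/\sqrt m$. By the maximum principle, this maximum is attained on $\{g=\epsilon\}$. On that set $|V_m|e^{mg}\ge c>0$ for large $m$, by (4.4). So (4.10) and (4.13) give
$$cJ_m\le CI_m+CJ_m/m,$$
and $J_m$ is bounded. Comparing the coefficients of $1/z$ in (4.13), we obtain
$$|h(\infty)|/\sqrt{W_n}\le I_m+\mathcal O(1/m).$$
Hence $\liminf W_n>0$. Under (F), (4.12) gives $\liminf W_n\ge|h(\infty)|^2/\|h\|^2$, which is arbitrarily close to $k(\alpha)$. ∎

## 5. Necessity of (F)

Assume (2), and fix a curve on which $D^*<\infty$ a.e. We show that it satisfies (F), which completes the proof of Theorem 1. The argument blows up the welding, and uses many degrees $m$ at the same scale.

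On the closed upper half-plane put $H_m(\xi)=\sqrt m\,U_m(\varphi_j(e^{-i\bar\xi}))$. This function is continuous and $2\pi$-periodic, and
$$H_m(\tau(x))=e^{imx}F_m(x).$$
The change of variable is anticonformal. So Section 3 gives $\int|\nabla H_m|^2=\mathcal O(m)$ and, by (3.4), $\int|\bar\partial H_m|^2=o(m)$ over a period strip.

Let $B(x,\delta)$ be the upper half-disc with diameter $[\tau(x-\delta),\tau(x+\delta)]$. A given point lies in $B(x,\delta)$ only for $x$ in an interval of length $2\delta$. By Fubini's theorem, for all $\delta>0$,
$$\int_0^L\Big(\int_{B(x,\delta)}|\nabla H_m|^2\Big)dx\le Cm\delta,\qquad\int_0^L\Big(\int_{B(x,\delta)}|\bar\partial H_m|^2\Big)dx\le o(m)\,\delta.\tag{5.1}$$

**A trace estimate.** Write $H_B$ for the mean of $H$ over $B$. For $H=H_m$ and $A<\infty$,
$$\frac1\delta\int_{|s-x|<\delta,\ D^*(s)\le A}|H(\tau(s))-H_{B(x,2\delta)}|^2\,ds\le C_A\int_{B(x,2\delta)}|\nabla H|^2.\tag{5.2}$$
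Indeed, consecutive radii in the chain $B(x,2\delta)\supset B(s,\delta)\supset B(s,\delta/2)\supset\cdots$ have ratio at most $A^2$. By Poincaré's inequality, $|H(\tau(s))-H_{B(x,2\delta)}|$ is at most $C_A$ times the sum of the $L^2$ norms of $\nabla H$ over these half-discs. By Fubini's theorem again,
$$\int_{|s-x|<\delta}\|\nabla H\|^2_{L^2(B(s,2^{-l}\delta))}\,ds\le2^{1-l}\delta\,\|\nabla H\|^2_{L^2(B(x,2\delta))}.$$
Minkowski's inequality gives (5.2).

**Choice of points.** Suppose (F) fails. Then there are $\varepsilon_0>0$, scales $\delta_\nu\to0$, and sets $X_\nu\subset[0,L]$ of measure greater than $\varepsilon_0$ on which $|r(x,\delta_\nu)-1|>\varepsilon_0$.

For each integer $q\ge1$ let $m=m(\nu,q)=\lceil1/(q\delta_\nu)\rceil$. By (3.4) and Lemma 5, we may pass to a subsequence so that $F_m\to f_q$ in $L^2_{\rm loc}(\mathbb R)$ for every $q$. Here $f_q$ is one of the extremal functions, so $f_q\ne0$ a.e.

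For all integers $q,R\ge1$, the following functions of $x$ are bounded in measure as $\nu\to\infty$:
$$D^*(x),\qquad\frac1{|f_q(x)|},\qquad\sum_{l\ge0}4^{-l}\int_{B(x,2^l\delta_\nu)}|\nabla H_m|^2.\tag{5.3}$$
By (5.1) and continuity of translations, the following tend to $0$ in $L^1[0,L]$:
$$\int_{B(x,R\delta_\nu)}|\bar\partial H_m|^2,\qquad\int_{-R}^R\Big(|F_m(x+t\delta_\nu)-f_q(x)|^2+\Big|\frac1{D^*(x+t\delta_\nu)}-\frac1{D^*(x)}\Big|\Big)dt.\tag{5.4}$$
Divide the nonzero functions in (5.4) by their $L^1$ norms. We then have countably many sequences bounded in measure. For the $i$th one, choose a threshold that is exceeded only on sets of measure less than $2^{-i}\varepsilon_0$. Hence there are points $x_\nu\in X_\nu$ along which each quantity in (5.3) is bounded and each quantity in (5.4) tends to $0$.

**The limit welding.** Put
$$\rho_\nu=\tau(x_\nu+\delta_\nu)-\tau(x_\nu-\delta_\nu),\qquad T_\nu(t)=\frac{\tau(x_\nu+t\delta_\nu)-\tau(x_\nu)}{\rho_\nu}.$$
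These increasing functions are locally uniformly bounded, because $D^*(x_\nu)$ is bounded. Pass to a pointwise limit $T$. Then $T(0)=0$ and $T(1)-T(-1)=1$.

Let $A=2\sup_\nu D^*(x_\nu)$. By (5.4), the sets $\{t:D^*(x_\nu+t\delta_\nu)\le A\}$ fill every bounded interval in measure. So $dT$ is a nonzero doubling measure. It follows that $T$ is a homeomorphism of $\mathbb R$, that $T^{-1}$ has polynomial growth, and that $T_\nu\to T$ locally uniformly.

We will show that $T$ is linear. Then $r(x_\nu,\delta_\nu)\to1$, a contradiction.

**The limit functions.** Put
$$\Theta_{\nu,q}(\xi)=\frac{H_m(\tau(x_\nu)+\rho_\nu\xi)}{e^{imx_\nu}f_q(x_\nu)}.$$
Then $\Theta_{\nu,q}(T_\nu(t))\to e^{it/q}$ in $L^2_{\rm loc}(dt)$. By (5.2) and (5.3), these functions are bounded in $W^{1,2}$ of every half-disc. Along a subsequence they converge weakly to a function $\Theta_q$, which is holomorphic by (5.4). We may also assume that $|\nabla\Theta_{\nu,q}|^2dA$ converges vaguely to a measure $\vartheta_q$ on the closed half-plane.

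Let $B'$ be the half-disc over $[T(t-2\delta),T(t+2\delta)]$. Passing to the limit in (5.2) gives
$$\frac1\delta\int_{|s-t|<\delta}|e^{is/q}-(\Theta_q)_{B'}|^2\,ds\le C\vartheta_q(\overline{B'}).$$
So $(\Theta_q)_{B'}\to e^{it/q}$ as $\delta\to0$, unless $T(t)$ is one of the countably many atoms of $\vartheta_q$. The value of $\Theta_q$ at the midpoint of the vertical radius of $B'$ differs from this mean by at most $C\|\nabla\Theta_q\|_{L^2(B')}\to0$. That midpoint tends to $T(t)$ nontangentially.

On each half-disc $\Theta_q$ has finite Dirichlet integral, so it belongs to the Hardy class $H^2$ there. We have shown that its nontangential boundary function on $\mathbb R$ is $e^{iT^{-1}/q}$ a.e. This function is continuous, so $\Theta_q$ extends continuously to $\mathbb R$ with these values.

Consequently $\Theta_1=\Theta_q^{\,q}$ for every $q$. The order of any zero of $\Theta_1$ would be divisible by every $q$, so **$\Theta_1$ has no zeros**.

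By (5.3) and the growth of $T^{-1}$, the Dirichlet integral of $\Theta_1$ over $\{|\xi|<R\}$ grows polynomially in $R$. By Poincaré's inequality, so does the integral of $|\Theta_1|^2$. The function $(|\Theta_1|-1)^+$, extended by zero to the lower half-plane, is subharmonic. So $\Theta_1$ has polynomial growth, and the Phragmén–Lindelöf principle gives $|\Theta_1|\le1$.

Thus $-\log|\Theta_1|$ is a nonnegative harmonic function that vanishes on $\mathbb R$. It therefore equals $a\operatorname{Im}\xi$ for some $a$. Hence $\Theta_1=e^{ia\xi}$ and $T^{-1}(\xi)=a\xi$. ∎

## 6. Proof of Theorem 2

If $\tau'>0$ a.e., then $r(x,\delta)\to1$ a.e., so (F) holds. By the F. and M. Riesz theorem, this applies to every rectifiable curve.

**(a)** Here $\tau'>0$ a.e., so only (L) needs proof. Let $\ell_0=\log^+\log^+(1/\tau')$. On at least half of any interval centred at $x$ we have $\sqrt{\ell_0}\le2M\sqrt{\ell_0}(x)$. This bounds the denominator of $D(x,\delta)$ from below, and gives
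$$\log D^*\le\log\big(4M(d\tau)\big)+\exp\big(4(M\sqrt{\ell_0})^2\big).$$
The weak $(1,1)$ and strong $(2,2)$ maximal inequalities now give (L).

**(b)** Let $g_j$ and $\omega_j$ be the Green function and harmonic measure of $G_j$ for $\varphi_j(0)$. Fix $z$, write $\varrho=\varrho(z)$, and let $B$ be the final position of the sliding disc.

The path of centres is covered by a Harnack chain of $\mathcal O(\varrho^{-2})$ discs. Hence $g_j(t)\ge e^{-C/\varrho^2}\operatorname{dist}(t,\partial B)$ in $B$. Comparison with the exterior of $B$ gives $g(t)\le|t-z|/\varrho$.

Extend both Green functions by zero. Near $z$ they are subharmonic, with Riesz measures $\omega_j$ and $\omega$, and they vanish at $z$. For small $s$, Jensen's formula therefore gives
$$\int_0^s\omega_j(\{|t-z|<u\})\,\frac{du}u\ \ge\ e^{-C'/\varrho^2}\int_0^s\omega(\{|t-z|<u\})\,\frac{du}u.$$
By differentiation of measures, $\tau'\ge e^{-C'/\varrho^2}$ a.e. So
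$$\log^+\log^+(1/\tau')\le C+2\log(1/\varrho),$$
and (a) applies.

For a piecewise analytic curve we may take $\varrho$ to be a constant times a power of the distance to the corners, since distinct analytic arcs have finite order of contact. Then $\log\varrho\in L^1(\omega)$, because the equilibrium potential is finite everywhere.

**Quasicircles and (c).** The interior and exterior Riemann maps of a quasicircle $\Gamma_j$ extend quasiconformally to the plane. By reflection, $\gamma$ is the exterior Riemann map composed with a map that is locally conformal across $\mathbb R$. So $\gamma$ and $\tilde\varphi(\xi)=\varphi_j(e^{-i\xi})$ are uniformly quasiconformal on discs of a fixed radius centred on $\mathbb R$. Since $\gamma=\tilde\varphi\circ\tau$ on $\mathbb R$, the welding is quasisymmetric and $D^*$ is bounded. This gives (L), and hence (c).

Rescale $\gamma$, $\tau$ and $\tilde\varphi$ at $x$ and $\tau(x)$, at scales $\delta_\nu\to0$, so that all three fix $0$ and $1$. By compactness there are subsequential limits with $\gamma_\infty=\varphi_\infty\circ T$ on $\mathbb R$. Here $\gamma_\infty$ and $\varphi_\infty$ are quasiconformal homeomorphisms of $\mathbb C$, conformal in the upper and lower half-plane respectively.

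If $T$ is the identity, these two conformal maps glue to a conformal automorphism of $\mathbb C$. So $\gamma_\infty$ is the identity on $\mathbb R$. Conversely, if $\gamma_\infty$ is the identity on $\mathbb R$, then $\varphi_\infty$ is an automorphism of the lower half-plane fixing $0,1,\infty$. So $T$ is the identity.

As in (4.1), condition (F) says that every sequence of scales tending to $0$ has a subsequence along which the rescalings of $\tau$ tend to the identity for a.e. $x$. Condition (1.1) says the same of $\gamma$. So the two are equivalent.

Finally, (1.1) produces subarcs that are arbitrarily close to segments after rescaling. The snowflake has no such subarcs, so Sections 3 and 5 show that (2) and (3) fail. ∎

## 7. Proof of Theorem 3

Shift the parameter so that $\gamma(0)=0$. The map $z\mapsto\sqrt{-z}$ sends $\Omega$, near $0$, to a domain with $C^\infty$ boundary. By the Kellogg–Warschawski theorem, for small $|\zeta|$ and small $t>0$,
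$$|\gamma(\zeta)|\asymp|\zeta|^2,\qquad g\ge c\sqrt t\ \text{ on the disc }|z+t|<t/2.$$
Near the tip we can slide in a disc of radius comparable to the width of the cusp. So we may take $\log(1/\varrho(\gamma(x)))\le C|x|^{-2a}$. At the two other corners the singularity is logarithmic. If $a<1/2$, Theorems 2(b) and 1 give $W_n\to1$. If $a=1/2$, then $\log\varrho$ is in weak $L^1$.

Let $a\ge1/2$. Recall from the proof of Theorem 4 that $\|F_m\|\le1$. Hence $|F_m|\le C\sqrt m$ and $|Q_m|\le Ce^{-mg}$ on $\{g\ge1/m\}$.

For small $t\ge1/m$, write $Q_m=Q^0+Q^1$, where $Q^0$ is the part of the Cauchy integral over $G\cap\{\operatorname{Re}z<4t\}$. This set has area at most $e^{-1/(2\sqrt t)}$. By the Cauchy–Schwarz inequality,
$$|Q^0(z)|\le e^{-1/(4\sqrt t)}/\operatorname{dist}(z,G).$$
The function $Q^1$ is holomorphic and bounded by $C/t$ in $|z|<3t$. On the disc $|z+t|<t/2$ we have $mg\ge c/\sqrt t$, and therefore
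$$|Q^1|\le|Q_m|+|Q^0|\le Ct^{-1}e^{-c/\sqrt t}.$$
By the two-constants theorem, the same bound holds in $|z|<2t$ with a smaller $c$.

Now let $m^{-1/2}\le x\le m^{-1/4}$ and $z=\gamma(x+i/m)$. Take $t=C_1x^2$, with $C_1\ge1$ so large that $|z|<2t$. Since $\overline G$ is a continuum, $\operatorname{dist}(z,G)\ge cg(z)^2=c/m^2$. The bounds above give
$$|F_m(x+i/m)|\le Cm^3e^{-c/x}.$$
For all other $x$ we use $\log|F_m|^2\le|F_m|^2$. By subharmonicity,
$$\log W_n\le\frac1{2\pi}\int_0^{2\pi}\log|F_m(x+i/m)|^2\,dx\le1+o(1)-c\log m.$$
So $W_n\to0$. ∎

## 8. The convergence assumption of Henegan and Miña-Díaz

For the unit disc with disjoint closed discs $\overline{B(c_j,r_j)}$ removed, put $T_j(z)=c_j+r_j^2z/(1-\bar c_jz)$. This map sends $\mathbb D$ into $B(c_j,r_j)$. The method of [HM] assumes that $\sum|T'(0)|<\infty$, the sum being over all finite compositions $T$ of the $T_j$. The authors conjecture that this always holds. It does not.

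Consider the integral operator with kernel $|1-\bar tz|^{-2}$ on $L^2(\{|z|\le R\},dA)$. Its Rayleigh quotient at the constant function is
$$R^{-2}\sum_{l\ge1}R^{4l}/l^2,$$
which tends to $\pi^2/6$ as $R\to1$. So for some $R<1$, its largest eigenvalue exceeds $1$. The corresponding eigenfunction $h$ is positive and continuous.

By Vitali's theorem, we can fill $\{|z|<R\}$, up to arbitrarily small area, with finitely many disjoint and arbitrarily small closed discs. The sum
$$\sum_j|T_j'(z)|\,h(T_j(z))=\sum_j\frac{r_j^2\,h(T_j(z))}{|1-\bar c_jz|^2}$$
is then uniformly close to the image of $h$ under the operator. So it is at least $h(z)$ for all $|z|\le R$. Iterating, the compositions of each fixed length contribute at least $h(0)/\max h$ to $\sum|T'(0)|$, and the series diverges. Theorem 1 applies to these domains nonetheless.
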